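\documentclass[12pt,oneside,reqno]{amsart}

\title{Polar Manifolds over a Simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
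\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ct}{\widetilde{\mathsf{C}}_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
Let a compact connected Lie group act polarly on a closed simply connected manifold $M$, with orbit space a spherical or Euclidean simplex whose Coxeter diagram is connected. We show that, in cohomogeneity at least three, $M$ is obtained from the isotropy representation of a symmetric space or from a Hermann action by a quotient construction. This proves, in these cohomogeneities, the conjecture of Fang, Grove and Thorbergsson on irreducible polar actions in non-negative curvature. In cohomogeneity two we obtain the same description for all diagrams other than $\mathsf{C}_3$ and $\Ct$, and we show that it can fail for $\Ct$.
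\end{abstract}

\maketitle

\section{Introduction}

An isometric action of a compact Lie group $G$ on a complete Riemannian manifold $M$ is called \emph{polar} if it has a \emph{section}, that is, a complete connected immersed submanifold which meets every orbit and always does so orthogonally. It is called \emph{hyperpolar} if the section is flat. The basic examples are the isotropy representations of symmetric spaces and the \emph{Hermann actions}, in which a symmetric subgroup of the isometry group acts on a symmetric space of compact type. Up to orbit equivalence, they exhaust the polar representations of connected groups \cite{Da} and the indecomposable hyperpolar actions of cohomogeneity at least two on symmetric spaces of compact type \cite{Ko1,Ko2}.

In this paper, $M$ is not assumed to be symmetric. F.~Fang, K.~Grove and G.~Thorbergsson proved in \cite{FGT} that a polar action of cohomogeneity at least two on a closed simply connected manifold of positive curvature is equivariantly diffeomorphic to a polar action on a symmetric space of rank one. The counterpart in non-negative curvature is a conjecture of theirs, see \cite{FGT,FG,Fa}: \emph{an irreducible polar action on a closed simply connected manifold of non-negative curvature should be equivariantly diffeomorphic to a quotient of a polar action on a symmetric space.} We take `irreducible' to mean that $M/G$ is a simplex of dimension $n\ge2$ whose dihedral angles form a connected Coxeter diagram.

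Fang and Grove showed in \cite{FG} that, in non-negative curvature, such a simplex is of the following kind. Let $W$ be an irreducible Coxeter group with $n+1$ generators which is finite or affine. It acts as a reflection group on $\Sigma_W=S^n$ or on $\Sigma_W=\R^n$, respectively.

\begin{defn}\label{def:type}
Let $G$ be a compact connected Lie group. A \textbf{polar $G$-manifold of type $W$} is a closed simply connected Riemannian manifold $M$ with a polar action of $G$ such that $M/G$ is isomorphic to $\Sigma_W/W$ as a smooth orbifold.
\end{defn}

Our main result is Theorem~\ref{thm:main}. It describes these manifolds, with no assumption on the curvature, for $n\ge2$ and all $W$ other than $\mathsf{C}_3$ and $\Ct$. The conjecture in cohomogeneity at least three is Corollary~\ref{cor:FGT}. For finite $W$ the theorem is essentially known, by the theory of compact spherical buildings \cite{FGT,KL,Ly}, and we include this case because it needs no extra work. The new case is the affine one. An approach to it through Euclidean buildings is proposed in \cite{Fa}, but we know of no proof in the literature.

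The plan of the proof is borrowed from the classification of quasi-Hamiltonian model spaces by K.~Paulus and B.~Van Steirteghem \cite{PVS}. The orbit space of such a space is an entire alcove. Using a theorem of F.~Knop \cite{Kn}, they replace it by its local models at the vertices, and they compare these models by means of the positive linear relation between the gradients of the simple affine roots. In our setting the local models are slice representations, and each of them determines a real semisimple Lie algebra. In Section~\ref{sec:local} we glue these algebras. The same positive relation forces the result to be a loop algebra. In Section~\ref{sec:proof} we show that the compact group $G$ only sees the values of the loops at finitely many real points, and these points determine the symmetric space.

Several other ideas have earlier sources. The reconstruction of a polar manifold from its isotropy groups is due to Grove and W.~Ziller \cite{GZ}. A Lie algebra was built directly from a polar representation in \cite{EH1}, and slices were used to study isoparametric submanifolds of Hilbert space in \cite{We,GH}. The link between Hermann actions and involutions of loop algebras is explained in \cite{HPTT,HG}. Lemma~\ref{lem:filt} adapts the presentation of involutory subalgebras in \cite{Be}, and Lemma~\ref{lem:points} was suggested by the classification of evaluation representations in \cite{NSS}.

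\subsection*{Notation}
The identity component of a Lie group $H$ is $H^\circ$, and the Lie algebras of $G,G_J,H$ are $\fg,\fg_J,\fh$. Curvature means sectional curvature. The \emph{amalgam} of a system of groups or Lie algebras and inclusions is its colimit.

\section{Prerequisites and main result}\label{sec:prereq}

In this section we recall the structure of a polar manifold along a chamber and state Theorem~\ref{thm:main}.

We index the generators of $W$ by $I=\{0,1,\dots,n\}$, with $n\ge2$, and write $(m_{jl})$ for the Coxeter matrix. Let $\fa$ be the Euclidean space spanned by unit vectors $\nu_j$, $j\in I$, with $\la\nu_j,\nu_l\ra=-\cos(\pi/m_{jl})$. If $W$ is finite, the $\nu_j$ form a basis, $\Sigma_W$ is the unit sphere of $\fa$, and the inequalities $\la\nu_j,a\ra\ge0$ define a fundamental simplex $\A$. If $W$ is affine, then $\Sigma_W=\fa$ and
\begin{equation}\label{eq:rel}
\sum_{j\in I}k_j\nu_j=0\quad\text{for some numbers }k_j>0.
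\end{equation}
In this case the alcove $\A$ may be taken to be any simplex with inward normals $\nu_j$, as all of these are similar.

The letters $J,J'$ always denote \emph{proper} subsets of $I$, viewed as subdiagrams. We write $j$ and $jl$ for $\{j\}$ and $\{j,l\}$ in subscripts, and call a connected subset with two elements a \textbf{bond}. Let $\fa_J$ be the span of the $\nu_j$ with $j\in J$, let $W_J$ be the corresponding subgroup of $W$, and let $\A_J$ be the set of points of $\A$ that lie on exactly the walls indexed by $J$.

\begin{thm}[see \cite{PT,AT,GZ}]\label{thm:polar}
A polar action of a compact connected group on a closed simply connected manifold has no exceptional orbits, and its sections are totally geodesic. The closure of a component of the regular set in the universal cover of a section maps homeomorphically onto the orbit space. For a polar $G$-manifold $M$ of type $W$, write $y:\Sigma_W\to M$ for this universal cover. Then the following hold.
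\begin{enumerate}[(a)]
\item All points of $y(\A_J)$ have the same isotropy group $G_J$. We put $H=G_\emptyset$.
\item The slice representation of $G_J$ is the sum of a trivial representation $\R^{n-|J|}$ and a polar representation $V_J$ with connected orbits.
\item The inward unit normals of the walls in $J$ span a section of $V_J$, which we identify with $\fa_J$. Its Weyl group is $W_J$, and the isotropy groups along its chamber are the $G_{J'}$ with $J'\subset J$.
\end{enumerate}
\end{thm}

We call the $V_J$ the \textbf{local models} of $M$. For $J'\subset J$, parallel transport along the closure of $y(\A_{J'})$ gives a $G_{J'}$-equivariant isometric embedding $V_{J'}\to V_J$ which is the identity on $\fa_{J'}$. There is only one such map, because $V_{J'}=G_{J'}\fa_{J'}$. We therefore regard these maps as inclusions. Note that $G_j/H$ is the unit sphere of $V_j$.

\begin{lem}\label{lem:pi1}
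The group $\pi_1(G/H)$ is normally generated by those spheres $G_j/H$ which are circles, and $H$ is generated by the subgroups $H\cap G_j^\circ$.
\end{lem}
\begin{proof}
The regular part of $M$ is homotopy equivalent to $G/H$. The stratum over $\A_J\ne\A_\emptyset$ has codimension $\dim V_J\ge2|J|$, and the meridians of the strata of codimension two are the circles in question. Since $\pi_1(M)=1$, the first claim follows by transversality. The second follows from the surjection $\pi_1(G/H)\to\pi_0(H)$, because $H\cap G_j^\circ$ is normal in $H$ and contains $H^\circ$.
\end{proof}

\begin{defn}\label{def:standard}
A \textbf{standard action} $(P,X)$ is one of the following.
\begin{center}
\begin{tabular}{l|p{6.1cm}|p{6.1cm}}
kind & $X$ & $P$\\ \hline
finite & the unit sphere of $\fp$, where $\fk\oplus\fp$ is a Cartan decomposition of a noncompact simple real Lie algebra & the connected subgroup of $\SO(\fp)$ with Lie algebra $\fk$\\ \hline
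affine & $U^r$ with a biinvariant metric, where $r\ge1$ and $U$ is a compact simply connected group with involutions $\rho_0,\rho_1$ & $U^{\rho_0}\times U^{r-1}\times U^{\rho_1}$, where $(p_0,\dots,p_r)$ sends $(x_s)_{s=1}^r$ to $(p_{s-1}x_sp_s^{-1})_{s=1}^r$\\ \hline
\end{tabular}
\end{center}
Let $L$ be a compact connected group which acts on $X$ through a subgroup of the image of $P$, with the same orbits as $P$. Let $\chi:L\to G$ be a homomorphism whose kernel acts freely on $X$. Then $L$ acts freely on $G\times X$ by $\ell\cdot(g,x)=(g\chi(\ell)^{-1},\ell x)$, and we call the quotient $G\times_LX$ a \textbf{standard $G$-manifold}.
\end{defn}

In the affine case $P$ is a symmetric subgroup of $X\times X$, so that its action is a Hermann action. In both cases $G\times_LX$ is a quotient of the polar action of $G\times L$ on the symmetric space $G\times X$. The quotient metric has non-negative curvature, and the action of $G$ is polar with orbit space $X/P$.

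\begin{thm}\label{thm:main}
Let $W$ be an irreducible finite or affine Coxeter group with $n+1\ge3$ generators.
\begin{enumerate}[(a)]
\item If $W$ is not of type $\mathsf{C}_3$ or $\Ct$, then every polar $G$-manifold of type $W$ is equivariantly diffeomorphic to a standard $G$-manifold. Its kind is finite or affine according as $W$ is.
\item There is a hyperpolar $\mathrm{Spin}(11)$-manifold of type $\Ct$ and dimension $51$ which is not equivariantly diffeomorphic to a standard one.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:FGT}
An irreducible polar action of cohomogeneity at least three of a compact connected group on a closed simply connected manifold of non-negative curvature is equivariantly diffeomorphic to a quotient of a polar action on a compact symmetric space.
\end{cor}
\begin{proof}
The universal cover of a section has non-negative curvature and carries a reflection group whose chamber is a simplex. By \cite{FG}, such a manifold is either a Euclidean space or equivariantly diffeomorphic to a sphere with a linear action. So Theorem~\ref{thm:main}(a) applies.
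\end{proof}

For flat sections, Definition~\ref{def:type} is satisfied automatically and $G\times X$ is a Lie group. Thus non-negative curvature becomes a conclusion.

\begin{cor}
A closed simply connected manifold with an irreducible hyperpolar action of cohomogeneity at least three of a compact connected group is diffeomorphic to a biquotient. It has an invariant metric of non-negative curvature for which the action is hyperpolar.
\end{cor}

\begin{rem}
\begin{enumerate}[(a),wide]
\item Theorem~\ref{thm:main} also proves the conjecture for the triangles $\mathsf{A}_3$, $\widetilde{\mathsf{A}}_2$ and $\widetilde{\mathsf{G}}_2$.
\item We do not treat type $\mathsf{C}_3$. There are exceptional actions of this type on the Cayley plane, and the corresponding geometries are classified in \cite{KL}.
\item We do not settle the conjecture for $\Ct$. In particular, we do not know whether the manifold in Theorem~\ref{thm:main}(b) has a polar metric of non-negative curvature.
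\end{enumerate}
\end{rem}

\section{Gluing the local models}\label{sec:local}

\emph{From now until the last subsection,} $M$ is a polar $G$-manifold of type $W$, and $W$ is not of type $\mathsf{C}_3$ or $\Ct$. In this section we construct a Lie algebra $\fs$ which contains all the local models and on which all the groups $G_J$ act. We start from Dadok's theorem, combined with Simons' theorems on holonomy systems.

\begin{thm}[\cite{Da,Si}, see also \cite{EH2}]\label{thm:dadok}
The space $V_J$ is the orthogonal sum of the $V_{J'}$, where $J'$ runs over the components of $J$, and its orbits are the products of their orbits. Let $J$ be connected with $|J|\ge2$, and let $\fk_J$ be the Lie algebra of the group of all orthogonal maps of $V_J$ that preserve every $G_J$-orbit. Then the following hold.
\begin{enumerate}[(a)]
\item There is a bracket $V_J\times V_J\to\fk_J$, unique up to a positive factor, which makes $\fs_J=\fk_J\oplus V_J$ the Cartan decomposition of a noncompact simple Lie algebra. In particular, every orthogonal map that preserves all orbits induces an automorphism of $\fs_J$.
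\item If $\fs_J$ has restricted root system $\mathsf{A}_2$ or $\mathsf{G}_2$, then $\fg_J\to\fk_J$ is surjective.
\end{enumerate}
\end{thm}

It follows that all $m_{jl}$ with $j\neq l$ lie in $\{2,3,4,6\}$. So if $n=2$, every bond is of type $\mathsf{A}_2$ or $\mathsf{G}_2$.

\begin{lem}\label{lem:system}
There are vectors $\alpha_j=\lambda_j\nu_j$ with $\lambda_j>0$, and semisimple Lie algebras with Cartan decompositions $\fs_J=\fk_J\oplus V_J$ for all $J$, with the following properties. The $\alpha_j$ with $j\in J$ are the simple restricted roots of $\fs_J$, the root spaces of the $\pm\alpha_j$ generate $\fs_J$, and the orbits of $\fk_J$ in $V_J$ are those of $G_J$. The inclusions $V_{J'}\subset V_J$ extend to inclusions $\fs_{J'}\subset\fs_J$.
\end{lem}
\begin{proof}
Let $J$ be connected with $|J|\ge2$, and let $J'\subset J$. The root spaces of the simple roots in $J'$ and their negatives generate a semisimple subalgebra of $\fs_J$, with one simple ideal for each component of $J'$. Its intersection with $V_J$ is the nontrivial part of the slice along the face $J'$ of the chamber. This is $V_{J'}$, with its given orbits. By Theorem~\ref{thm:dadok}(a), the ratio of the lengths of the two simple roots of a bond therefore does not depend on $J$.

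This ratio is $1$ when $m_{jl}=3$. The diagram of $W$ is a tree or a simply laced cycle, so there are numbers $\lambda_j$ having all these ratios. Scale the bracket of each $\fs_J$ so that its simple roots have the lengths $\lambda_j$. By uniqueness we then have $\fs_{J'}\subset\fs_J$ for connected $J'\subset J$ with $|J'|\ge2$.

Two bonds containing $j$ induce the same algebra $\fs_j=\fk_j\oplus V_j$. For $n\ge3$ this holds because their union is a connected proper subset of $I$. For $n=2$ their root systems are reduced, so both give $\so(V_j)\oplus V_j$ with the bracket of constant curvature $-\lambda_j^2$. For disconnected $J$ we take the direct sum over the components.
\end{proof}

We write $\theta$ for the Cartan involutions and $K_J$ for the simply connected group with Lie algebra $\fk_J$. We grade $\fs_J=\bigoplus_d\fs_J^d$ by the height of restricted roots and put $\fs_J^+=\bigoplus_{d>0}\fs^d_J$. Then $\fs_J^{\pm1}=\bigoplus_{j\in J}\fs_j^{\pm1}$ and $\fs_J^0=\fa_J\oplus\fm_J=\sum_{j\in J}\fs^0_j$, where $\fm_J$ is the centralizer of $\fa_J$ in $\fk_J$.

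When $n\ge3$, any three nodes lie in a common local model. The next lemma replaces this fact when $n=2$.

\begin{lem}\label{lem:n2}
If $n=2$, there are $H$-equivariant homomorphisms $\fk_J\to\fg_J$ which are compatible with the inclusions and with the actions on $V_J$.
\end{lem}
\begin{proof}
Fix an invariant scalar product on $\fg$, and let $\fn_J\subset\fh$ be the kernel of $\fg_J$ on $V_J$. Let $J$ be a bond. By Theorem~\ref{thm:dadok}(b), the ideal $\fg_J\cap\fn_J^\perp$ is identified with $\fk_J$. Either $\fk_J$ is simple, or it is $\so(4)$ and $\fm_J=0$. In both cases the space $\{v+\theta v:v\in\fs_j^1\}$, $j\in J$, is orthogonal to $\fm_J$, and so it is identified with $\fg_j\cap\fh^\perp$. This identification is determined by the action on $\nu_j$, and the space generates $\fk_j$. Hence $\fk_j\to\fg_j$ does not depend on the bond.

Now let $j,l$ be nonadjacent. All the $V_j$ have the same dimension $e+1$, with $e\in\{1,2,4,8\}$. The image of $\fk_j=\so(e+1)$ fixes $\nu_l$, so it acts on $V_l$ through a homomorphism to $\so(e)$, which must be zero. The same holds with $j$ and $l$ exchanged. The images of $\fk_j$ and $\fk_l$ lie in the ideal $\fg_{jl}\cap\fn_{jl}^\perp$, which acts faithfully on $V_{jl}$. So they commute.
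\end{proof}

Let $\Gamma$ be the compact group of all families $(\gamma_J)$, indexed by the bonds, such that $\gamma_J\in\Aut(\fs_J)$ commutes with $\theta$, fixes $\fa_J$ pointwise, and the $\gamma_J$ agree on the subalgebras $\fs_j$. Put $\fd=\Lie\Gamma$. By Theorem~\ref{thm:dadok}(a) there is a natural homomorphism $H\to\Gamma$. The group $\Gamma$ acts faithfully on each of the spaces
\[\fs^{\pm1}:=\bigoplus_{j\in I}\fs_j^{\pm1}.\]

Let $\fm_j$ act on $\fs_l^{\pm1}$ by the bracket of $\fs_{jl}$. This defines a $\Gamma$-equivariant homomorphism $\fm_j\to\fd$. Indeed, if $n\ge3$ and $J$ is a bond, then $\fm_j$ normalizes $\fs_J$ inside $\fs_{J\cup\{j\}}$. If $n=2$, then $\fm_j$ acts through $\fh$ by Lemma~\ref{lem:n2}. Let $\fm$ be the sum of the images, which is an ideal of $\fd$.

We put $\fs^0=\fa\oplus\fm$, where $a\in\fa$ is central in $\fs^0$ and acts on $\fs_j^{\pm1}$ by $\pm\la\alpha_j,a\ra$. Then $\fs^0$ acts faithfully on $\fs^1$ and on $\fs^{-1}$. Define $\fs_j^1\times\fs_l^{-1}\to\fs^0$ by the bracket of $\fs_j$ if $j=l$, and as zero otherwise. This map is $\fs^0$-equivariant, so $\fs^{-1}\oplus\fs^0\oplus\fs^1$ is a local Lie algebra.

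By \cite[Proposition 4]{Ka1}, a local Lie algebra generates a unique \emph{minimal} graded Lie algebra. Minimal means that for $d\ge2$ no nonzero element of degree $\pm d$ commutes with all elements of degree $\mp1$. We denote this algebra by $\fs=\bigoplus_d\fs^d$ and its positive part by $\fs^+$. By uniqueness, $\Gamma$ and $\theta$ act on $\fs$, and the grading refines to a grading by $\Z^I$. We write $\fs=\fk\oplus\fp$ for the eigenspace decomposition of $\theta$.

\begin{lem}\label{lem:embed}
\begin{enumerate}[(a)]
\item The subalgebra of $\fs$ generated by $\fs_J^{\pm1}$ is $\fs_J$.
\item The only graded ideals of $\fs$ are $0$ and $\fs$.
\item Every nonzero vector of $V_j$ generates $\fp$ as a $\fk$-module.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Call this subalgebra $\ft$. The kernel $\fz$ of the action of $\ft^0$ on $\fs_J^{\pm1}$ is central in $\ft$, and by construction $\ft/\fz$ has the same local part as $\fs_J$. It is minimal, because $\fs_l^{\mp1}$ commutes with $\ft^{\pm d}$ for $l\notin J$ and $d\ge1$. As $\fs_J$ is minimal too, $\ft$ is a central extension of the semisimple algebra $\fs_J$. Since $\ft$ is perfect, $\fz=0$.

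(b) By minimality and the faithfulness of $\fs^0$, a nonzero graded ideal meets $\fs^1$ or $\fs^{-1}$. The $\alpha_j$ are distinct weights of $\fa$, so it meets some $\fs_j$. It then contains the simple algebra of every bond through $j$. Since the diagram is connected, it is $\fs$.

(c) For every bond $J$ the $\fk_J$-module $V_J$ is irreducible, so the submodule contains all the $V_l$. For $v\in\fs^1$ and $w\in\fs^d$ with $d\geq 1$, we have $[v+\theta v,w-\theta w]\equiv[v,w]-\theta[v,w]$ modulo terms of degree $\pm(d-1)$. The claim follows by induction on $d$.
\end{proof}

Next we identify $\fs$. This is where \eqref{eq:rel} enters.

\begin{prop}\label{prop:KM}
\begin{enumerate}[(a)]
\item The algebra $\fs^+$ is the amalgam of the $\fs_J^+$.
\item If $W$ is finite, then $\fs$ is a finite-dimensional simple Lie algebra with Cartan involution $\theta$.
\item If $W$ is affine, there are a compact semisimple Lie algebra $\fu$, involutions $\rho_0,\rho_1$ of $\fu$ and an integer $m\ge1$ with $(\rho_1\rho_0)^m=1$ such that $\fs_\C$ is the algebra of finite sums
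\[u(\tau)=\sum_d e^{\pi id\tau/m}u_d,\quad u_d\in\fu_\C,\qquad\text{with }u(\tau+2)=\rho_1\rho_0u(\tau),\]
graded by $d$. The spaces $\fk$ and $\fq:=i\fp$ consist of those $u$ which map $\R$ to $\fu$ and satisfy
\begin{equation}\label{eq:sym}
u(-\tau)=\pm\rho_0u(\tau),\qquad u(2-\tau)=\pm\rho_1u(\tau),
\end{equation}
with the upper signs for $\fk$ and the lower signs for $\fq$.
\item If $\fd\ne\fm$, then $W$ is affine, $\dim\fd/\fm=1$ and $\dim V_j=3$ for all $j$. Moreover, no element of $\fd\setminus\fm$ then preserves a nonzero proper ideal of $\fk$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{A Cartan matrix.} Extend $\theta$ linearly to $\fs_\C$, and let $\omega$ be its antilinear extension. The algebra $\fr_J=\fs_J+\fs^0$ is the direct sum of $\fs_J$ and an ideal of $\fs^0$. So it is reductive, and $\omega$ is a compact conjugation of its complexification. Fix a Cartan subalgebra of $\fs^0$, which is then one of every $\fr_J$, and a system of positive roots of $\fs^0_\C$. Declare the roots of positive degree to be positive too. The simple roots of $\fr_{J,\C}$ are those of $\fs^0_\C$ together with the lowest weights of the $\fs^1_{j,\C}$, $j\in J$.

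Let $B$ index all these simple roots, and choose Chevalley generators $e_b$, $f_b=-\omega e_b$, $h_b$ for $b\in B$. They generate $\fs_\C$. Since $n\ge2$, any two elements of $B$ belong to a common $\fr_J$. So the generators satisfy the Chevalley--Serre relations of a generalized Cartan matrix $A$.

The vector $\alpha_j\in\fs_j$ is dominant and has a nonzero component in each simple ideal of $\fs_{j,\C}$. Hence it is a combination of all simple coroots of $\fs_{j,\C}$ with positive coefficients. Every $b\in B$ belongs to some $\fs_{j,\C}$, because $\fs^0=\sum_j\fs_j^0$. In particular, each indecomposable block of $A$ contains a root of degree one. Furthermore, every combination $h$ of the $\nu_j$, $j\in I$, with positive coefficients has the form
\[h=\sum_{b\in B}c_bh_b\quad\text{with all }c_b>0.\]
If $W$ is affine, we can take $h=0$ by \eqref{eq:rel}. If $W$ is finite, we can arrange that $\la\alpha_j,h\ra>0$ for all $j$. Evaluating the simple roots on $h$ and applying the trichotomy \cite[Theorem 4.3]{Ka2}, we find that all blocks of $A$ are of affine type in the first case and of finite type in the second.

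By the theorem of Serre and Gabber--Kac \cite[Theorem 9.11]{Ka2}, $\fs_\C$ is a graded quotient of the derived Kac--Moody algebra $\fg'(A)$. Modulo its center, $\fg'(A)$ is a sum of graded simple ideals, one for each block. None of them is killed, and $\fs$ has no center. So $\fs_\C$ is $\fg'(A)$ modulo its center. By Lemma~\ref{lem:embed}(b), the conjugation $\theta\omega$ permutes the blocks transitively. Thus there is either one block, or there are two and $\theta$ exchanges them. In particular (b) holds.

\emph{Proof of (a).} Let $\tilde\fs^+$ be the amalgam. The algebra $\fs^0$ acts on it by derivations. Let $\fn^0$ be the sum of the positive root spaces of $\fs^0_\C$. Then $\fn^0\ltimes\tilde\fs^+_\C$ is generated by the $e_b$, which satisfy the Serre relations there. So it is a quotient of the positive nilpotent part of $\fg'(A)$. The latter maps isomorphically onto $\fn^0\oplus\fs^+_\C$, which proves (a).

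\emph{Proof of (c).} Suppose there is one block. By \cite[Theorems 7.4, 8.3 and 8.5]{Ka2} there is a graded isomorphism $\fs_\C\cong\bigoplus_dt^d\dot\fs_d$. Here $\dot\fs$ is a simple complex Lie algebra and $\dot\fs_d$ is the $e^{2\pi id/m}$-eigenspace of an automorphism $\sigma$ with $\sigma^m=1$. Choose a $\sigma$-stable compact real form $\fu$ of $\dot\fs$ containing the $ih_b$. The conjugation $t^dv\mapsto t^{-d}\bar v$ sends $e_b$ to a negative multiple of $f_b$. After rescaling the images of the generators, it is $\omega$.

Let $\mu$ be multiplication by $t^m$. The operator $\mu\theta\mu\theta$ has degree zero and commutes with $\ad\fs_\C$, so it is a scalar. This scalar has modulus one, because $\omega$ commutes with $\theta$ and $\omega\mu\omega=\mu^{-1}$. After multiplying $t$ by a suitable number of modulus one, it is $1$. Then $\theta$ preserves the kernel $(\mu-1)\fs_\C$ of evaluation at $t=1$. It thus induces an involution $\rho_0$ of $\fu$ with
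\[\theta(t^dv)=t^{-d}\rho_0v .\]
If there are two blocks, we realize the first ideal and its conjugation $\omega$ as above and carry this over to the second by $\theta$. The same formulas then hold with $\fu\oplus\fu$, $(\sigma,\sigma^{-1})$ and the flip in place of $\fu$, $\sigma$ and $\rho_0$. In both cases $\rho_0\sigma\rho_0=\sigma^{-1}$. Put $\rho_1=\sigma\rho_0$ and $t=e^{\pi i\tau/m}$.

\emph{Proof of (d).} The compact algebra $\fd$ is the sum of $\fm$ and an ideal which acts trivially on $\fs^0$. An element of this ideal multiplies $e_b$ and $f_b$ by opposite scalars. So it is uniquely the sum of $\ad h$, with $h\in\fs^0_\C$, and a combination of the degree derivations $D_k$ of the affine blocks. It commutes with $\theta$, which reverses degrees. Hence $h\in\fm_\C$, and the combination is zero unless there are two affine blocks and it is a multiple of $D_1-D_2$.

In that case each $\fs_{j,\C}$ splits along the blocks, so $\fs_j\cong\mathfrak{sl}_2(\C)$. Also, $\fk_\C$ projects isomorphically onto the first loop algebra. An ideal preserved by an element of $\fd\setminus\fm$ becomes a graded ideal there, and so is $0$ or $\fk$.
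\end{proof}

Since $\ad e_b$ and $\ad f_b$ are locally nilpotent, $\fs$ is a sum of finite-dimensional $\fs_J$-modules. Hence $K_J$ acts on $\fs$. From now on we view $\fk$ and $\fd$ as algebras of derivations of $\fs$, so that $\fk\cap\fd=\fm$.

\begin{prop}\label{prop:iota}
There are compatible continuous and locally finite actions $\iota:G_J\to\Aut(\fs)$ which extend the actions on $V_J$ and the map $H\to\Gamma$. They induce isomorphisms
\begin{equation}\label{eq:iota}
\fg_J/\fh\longrightarrow(\fk_J+\fd)/\fd .
\end{equation}
\end{prop}
\begin{proof}
Suppose $n\ge3$. Given $g\in G_j$, choose $k\in K_j$ with $k\nu_j=g\nu_j$. For every $J$ containing $j$, the map $k^{-1}g$ of $V_J$ fixes $\fa_J$ pointwise and preserves all orbits. So it preserves each $V_{J'}\subset V_J$ and the orbits in it. Every bond lies in such a $J$, so Theorem~\ref{thm:dadok}(a) gives an element $\gamma\in\Gamma$ which agrees with $k^{-1}g$ on all the $V_l$. It then agrees with $k^{-1}g$ on $V_J$, since on a component with at least two nodes both are automorphisms.

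Thus $\iota(g):=k\gamma$ agrees with $g$ on every $V_J$ with $j\in J$. These spaces generate $\fs$. So $\iota(g)$ is independent of $k$, and $\iota$ is a homomorphism on $G_j$. As $k$ can be chosen locally as a smooth function of $g$, the action is smooth and $\iota(\fg_j)\subset\fk_j+\fd$.

The $G_J$-translates of the chamber of $V_J$ form the spherical building of $\fs_J$, and the chamber is a strict fundamental domain for $G_J$. Hence $G_J$ is a finite product of subgroups $G_j$ with $j\in J$. If $|J|<n$, then every $J\cup\{l\}$ is proper, and a word in these subgroups acts on $V_{J\cup\{l\}}\subset\fs$ as its product in $G_J$ does. So $\iota$ extends to $G_J$. If $|J|=n\ge3$, the building is simply connected. Then $G_J$ is the amalgam of the $G_{J'}$ with $J'\subsetneq J$, see \cite[Chapter II.12]{BH}, and again $\iota$ extends. The extension takes values in $K_J\Gamma$, so it is locally finite. It is continuous because $G_J$ is a finite product of the compact groups $G_j$. As the $\fg_j$ generate $\fg_J$, we get $\iota(\fg_J)\subset\fk_J+\fd$.

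Suppose $n=2$. Lemma~\ref{lem:n2} gives a homomorphism $K_J\to G_J$, $k\mapsto\bar k$, and a surjection $K_J\rtimes H\to G_J$. The group $K_J\rtimes H$ acts on $\fs$. To see that this action descends, we must show that $k$ and $\bar k\in H$ act alike whenever $k$ lies in the pointwise stabilizer $Z_J\subset K_J$ of $\fa_J$. The proof of Lemma~\ref{lem:pi1}, applied to $V_J$, and the equality $\fm_J=\sum_{j\in J}\fm_j$ show that $Z_J$ is generated by the images of the $Z_j$. For $k\in Z_j$, the two actions agree on every $V_{jl}$, and hence on $\fs$.

Finally, both sides of \eqref{eq:iota} are identified with the tangent space of the orbit through a regular point of $\fa_J\subset V_J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We keep the notation of Section~\ref{sec:local}. Let $\hat\fg_J=\{(\iota\xi,\xi):\xi\in\fg_J\}$ and $\hat\fh=\hat\fg_\emptyset$, and let
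\[\fl\subset(\fk+\fd)\oplus\fg\]
be the subalgebra generated by all the $\hat\fg_J$. The first step is to show that $\fl$ has no more isotropy than was put in.

\begin{lem}\label{lem:filt}
The first projection induces a bijection $\fl/\hat\fh\to(\fk+\fd)/\fd$. In particular, the preimage of $\fk_J+\fd$ in $\fl$ is $\hat\fg_J$.
\end{lem}
\begin{proof}
For $d\ge0$, let $F^d$ be spanned by $\fd$ and the elements $v+\theta v$ with $v\in\fs^e$, $1\le e\le d$. This is a Lie algebra filtration of $\fk+\fd$, and $\bigoplus_{d\ge1}F^d/F^{d-1}=\fs^+$. Pull it back to $\hat\fg_J$. By \eqref{eq:iota} we get a filtration with $F^0\hat\fg_J=\hat\fh$ and with positive graded part $\fs_J^+$.

Let $\fl^d$ be spanned by the iterated brackets of elements $\xi_k\in F^{d_k}\hat\fg_{J_k}$ with $\sum_kd_k\le d$. Then $\fl^0=\hat\fh$. Because $\hat\fh$ preserves every $F^d\hat\fg_J$, the graded algebra $\fn=\bigoplus_{d\ge1}\fl^d/\fl^{d-1}$ is generated by compatible homomorphic images of the $\fs_J^+$. Proposition~\ref{prop:KM}(a) gives a surjection $\fs^+\to\fn$. Its composition with the map $\fn\to\fs^+$ induced by the first projection is the identity. So both maps are bijective, and the lemma follows.
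\end{proof}

The next proposition produces the standard action. In it we replace $P$ by its image in the isometry group of $X$.

\begin{prop}\label{prop:model}
We have $\fl\subset\fk\oplus\fg$. There are a standard action $(P,X)$ of type $W$, with section $x:\Sigma_W\to X$ and isotropy groups $P_J$, and a surjective homomorphism $\ev:\fk\to\Lie P$ with the following properties.
\begin{enumerate}[(a)]
\item $\ker(\ev)\oplus0\subset\fl$.
\item The $P_J$ act faithfully and compatibly on $\fs$. The map $\ev$ restricts to an isomorphism $\fk_J+\fm\to\Lie P_J$ which respects the actions on $\fs$.
\item The local model of $X$ at $J$ is $V_J\subset\fs$, with its section $\fa_J$ and its chamber.
\end{enumerate}
\end{prop}

\subsection*{Case: $W$ is finite}
By Proposition~\ref{prop:KM}, $\fs$ is simple and $\fd=\fm$. The subspace $\fa$ is maximal abelian in $\fp$, and the $\alpha_j$ are the simple restricted roots. We take for $X$ the unit sphere of $\fp$, for $x$ the inclusion and for $\ev$ the identity. Proposition~\ref{prop:model} is then the usual description of the isotropy representation.

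\subsection*{Case: $W$ is affine}
We use the realization in Proposition~\ref{prop:KM}(c) and identify $\fk$ with $\fk\oplus0$. Put
\[\fe=(\fk+\iota\fh)\oplus\fg\quad\text{and}\quad\fc=\fm\oplus\fg .\]
Then $\fl\subset\fe$. This is clear if $\fd=\fm$. Otherwise Proposition~\ref{prop:KM}(d) shows that $(\fk+\fd)/\fk$ is abelian and that $G_j/H=S^2$. The latter gives $\fg_j=\fh+[\fg_j,\fg_j]$, and so $\iota\fg_j\subset\fk+\iota\fh$.

By Lemma~\ref{lem:filt} we have $\fe=\fl+\fc$. Let $\fj$ be the largest $\fc$-stable subspace of $\fl$. It is an ideal of $\fe$, because the enveloping algebras satisfy $\mathcal U(\fe)=\mathcal U(\fl)\,\mathcal U(\fc)$.

Put $z=\cos\pi\tau$, $R=\R[z]$ and $S=R\sin\pi\tau$. Both $\fk$ and $\fq$ are finitely generated $R$-modules, and multiplication by an element of $S$ maps each of them into the other. Consider the $R$-module
\[\Phi=\{\phi\in S:\phi\fq\subset\fj\}.\]
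By Lemma~\ref{lem:embed}(c),
\begin{equation}\label{eq:test}
\phi\in\Phi\iff\phi w\in\fj,\qquad\text{for any nonzero }w\in iV_j .
\end{equation}
Fix $j\in I$, a nonzero $v\in\fs_j^1$, and $a\in\fa_j$ with $\la\alpha_j,a\ra=1$. For $\phi\in S$, the element $\phi\,ia\in\fk$ commutes with $\fc$.

\begin{lem}\label{lem:finite}
We have $\Phi\ne0$ and $\fe=\fk\oplus\fg$, and $\fe/\fj$ is finite-dimensional. For every $\phi\in S$, the operator $\ad(\phi\,ia)$ on $\fe/\fj$ is semisimple with imaginary eigenvalues.
\end{lem}
\begin{proof}
Since $\fl$ has finite codimension in $\fe$, it contains $\phi\,ia$ for some $\phi\ne0$. This element commutes with $\fc$, so it lies in $\fj$, and $\phi\in\Phi$ by \eqref{eq:test}. Thus $\fj$ contains $\phi^2\fk$ and has finite codimension.

Suppose $\iota\fh\not\subset\fm$. Proposition~\ref{prop:KM}(d), applied to $\fj\cap\fk$, gives $\fk\subset\fl$. By Lemma~\ref{lem:filt} we get $\fk_j\oplus0\subset\hat\fg_j$. This is absurd, as $\hat\fg_j$ projects injectively to $\fg$. Hence $\fe=\fk\oplus\fg$.

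Let $C$ be the connected group of automorphisms of $\fe/\fj$ generated by $\fc$. It is bounded, because $\Gamma\times G$ is compact. An invariant scalar product on $\fc$ induces a norm $|\cdot|$ on $\fe/\fl=\fc/(\fc\cap\fl)$. By the definition of $\fj$,
\[\|\xi\|=\sup_{\gamma\in C}|\gamma\xi \bmod\fl|\]
is a $C$-invariant norm on $\fe/\fj$. Write $\phi\,ia=\eta+\zeta$ with $\eta\in\fc$ and $\zeta\in\fl$. Then $\zeta$ commutes with $\eta$ and acts on $\fc$ as $-\ad\eta$. So $\exp(t\ad\zeta)$ normalizes $C$ and acts isometrically on $\fe/\fl$, and hence preserves $\|\cdot\|$. The same is true of $\exp(t\ad\eta)\in C$. Therefore $\ad(\phi\,ia)$ generates a group of isometries.
\end{proof}

\begin{lem}\label{lem:points}
There is a finite set $T=\{0=t_0<t_1<\dots<t_r=1\}$ such that $\fl$ contains every $u\in\fk$ which vanishes on $T$.
\end{lem}
\begin{proof}
Write $\Phi=f(z)S$ and put $w=i(v-\theta v)$. By \eqref{eq:test}, the map $\psi\mapsto\psi w$ embeds $S/\Phi\cong R/(f)$ in $\fe/\fj$. We have
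\[\ad(\phi\,ia)^2(\psi w)=-\phi^2\psi w .\]
By Lemma~\ref{lem:finite}, the eigenvalues of multiplication by $\phi^2$ on $R/(f)$ are therefore real and non-negative. Taking $\phi^2=1-z^2$ and $\phi^2=z^2(1-z^2)$, we see that all complex roots of $f$ lie in $[-1,1]$.

Let $T$ consist of $0$, $1$ and the $t\in(0,1)$ with $f(\cos\pi t)=0$, and put
\[\phi=\sin\pi\tau\prod_{s=1}^{r-1}(z-\cos\pi t_s).\]
A power of $\phi^2$ is divisible by $f^2(1-z^2)$, so $\ad(\phi\,ia)$ is nilpotent on $\fe/\fj$. Being semisimple, it is zero. Hence $\phi w=[\phi\,ia,v+\theta v]$ lies in $\fj$, and $\phi\in\Phi$.

The complex zeros of $\phi$ are simple and form the set $\pm T+2\Z$. If $u\in\fk$ vanishes on $T$, it vanishes on this set by \eqref{eq:sym}. So $u\in\phi\fq\subset\fl$.
\end{proof}

We can now prove Proposition~\ref{prop:model} in this case. Let $U$ be the simply connected group with Lie algebra $\fu$, and let $(P,X)$ be the standard action given by $U,\rho_0,\rho_1$ and $r$. Put $\delta_s=t_s-t_{s-1}$, and give the $s$-th factor of $X$ the negative of the Killing form, divided by $\delta_s$. Define
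\[\ev(u)=(u(t_0),\dots,u(t_r)),\qquad x(a)=(\exp(\delta_s\,ia))_{s=1}^r\quad(a\in\fa).\]
Here $ia\in\fq$ is a constant loop, on which $\rho_0$ and $\rho_1$ act by $-1$. The map $\ev$ is surjective by trigonometric interpolation, and (a) is Lemma~\ref{lem:points}.

The operator $\nabla_a=\frac{d}{d\tau}+\ad(ia)$ acts on the part of $\fs_\C$ of multidegree $(d_j)$ by the scalar $i\sum_jd_j(\pi/m+\la\alpha_j,a\ra)$. We choose
\[\A=\{a\in\fa:\pi/m+\la\alpha_j,a\ra\ge0\text{ for all }j\in I\}.\]
The entries of a multidegree never have opposite signs. So for $a\in\A_J$ the kernel of $\nabla_a$ is $(\fs_J+\fs^0)_\C$.

The isotropy group of $x(a)$ consists of the tuples $(g(t_s))_s$, where
\[g(\tau)=\exp(-\tau\,ia)\,g(0)\exp(\tau\,ia),\qquad g(0)\in U^{\rho_0},\quad g(1)\in U^{\rho_1}.\]
Such a path satisfies \eqref{eq:sym} with the upper signs, and so $\Ad g(\tau)$ defines an automorphism of $\fs$. This automorphism is trivial exactly when $g$ is constant and central, that is, when the tuple acts trivially on $X$. The Lie algebra of the group of these paths is $\fk\cap\ker\nabla_a=\fk_J+\fm$.

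In the left trivialization, the tangent space of the orbit at $x(a)$ consists of the vectors
\[\bigl(e^{-\delta_s\ad(ia)}\xi_{s-1}-\xi_s\bigr)_{s=1}^r,\qquad(\xi_0,\dots,\xi_r)\in\Lie P.\]
Its orthogonal complement consists of the vectors $(\delta_su(t_s))_{s=1}^r$, where $u:\R\to\fu$ satisfies $\nabla_au=0$, $u(0)\perp\fu^{\rho_0}$ and $u(1)\perp\fu^{\rho_1}$. These $u$ form the space
\[\fq\cap\ker\nabla_a=i(\fa+V_J),\]
and the isotropy group acts on it by $\Ad g(\tau)$. The vectors with $u\in i\fa$ are normal to the orbit for every $a\in\fa$, and they form the tangent space of the flat $x(\fa)$. For $a\in\A_\emptyset$ they fill the normal space. So $x$ is a section, and $\A_\emptyset$ is a component of its regular set. By Theorem~\ref{thm:polar}, $X/P=\A$. An element of $P_J$ fixes $x(\A_J)$ pointwise, so its path $g$ is the same for all $a$ in the closure of $\A_J$. This proves (b) and (c).

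\subsection*{Conclusion of the proof of part (a)}
By Proposition~\ref{prop:model} we have $\iota\fg_J\subset\fk_J+\fm$, and so $\iota(G_J^\circ)\subset P_J$. An element of $\iota(H\cap G_j^\circ)$ lies in $P_j$ and fixes $\nu_j$, so it lies in $P_\emptyset$. Lemma~\ref{lem:pi1} now gives $\iota(H)\subset P_\emptyset$. As $G_J=G_J^\circ H$, we obtain $\iota(G_J)\subset P_J$. The two groups have the same orbits in $V_J$, so
\begin{equation}\label{eq:PJ}
P_J=\iota(G_J)P_\emptyset .
\end{equation}

Let $L\subset P\times G$ be the connected Lie subgroup with Lie algebra $(\ev\oplus\mathrm{id})(\fl)$. It acts on $X$ through the first projection. Let $\chi:L\to G$ be the second projection. The graphs $\hat G_J=\{(\iota g,g):g\in G_J\}$ are contained in $L$, again by Lemma~\ref{lem:pi1}. We put $\hat H=\hat G_\emptyset$.

The first projection of $\fl$ and $\fm$ together span $\fk$, and $\ev(\fm)$ fixes the section. Hence $Lx(a)$ is open in $Px(a)$ for all $a\in\A$. Being homogeneous, it is also complete. So $L$ and $P$ have the same orbits.

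Let $a\in\A_\emptyset$ and $O=Px(a)$. By Lemma~\ref{lem:filt} and Proposition~\ref{prop:model}(a), the stabilizer of $x(a)$ in $L$ has the same Lie algebra as $\hat H$. So $L/\hat H\to O$ is a connected covering. By Lemma~\ref{lem:pi1}, applied to $X$, the group $\pi_1(O)$ is normally generated by circles of the form $P_jx(a)$. If $\ell\in L$ fixes $x(a)$, then $\ell\hat G_j/\hat H$ maps bijectively onto $P_jx(a)$. Thus every lift of these circles is closed, and the covering is trivial. It follows that $L$ is compact and that the stabilizer is $\hat H$. By \eqref{eq:PJ}, the stabilizer in $L$ of a point of $x(\A_J)$ is $\hat G_J$.

The map $\chi$ sends $\hat G_J$ isomorphically onto $G_J$. So its kernel acts freely on $X$, and $G\times_LX$ is a standard $G$-manifold with the same isotropy groups and local models as $M$. Therefore
\[G\times_LX\to M,\qquad[g,x(a)]\mapsto g\,y(a)\quad(a\in\A),\]
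is an equivariant bijection.

We check that it is a diffeomorphism, as in \cite{GZ}. In slice coordinates it is given by a $G_J$-equivariant germ of a map of $\R^{n-|J|}\oplus V_J$ to itself, which restricts to a $W_J$-equivariant germ of a diffeomorphism of $\R^{n-|J|}\oplus\fa_J$. Let $p_1,\dots,p_n$ be basic invariants of $W_J$ on the latter space. By the smooth version of Solomon's theorem (see \cite{Mi}), the restriction has the form $\sum_kf_k(p_1,\dots,p_n)\operatorname{grad}p_k$ with smooth $f_k$. By Chevalley's restriction theorem, the $p_k$ extend to invariant polynomials on the slice, and the same formula then describes the whole germ. So the map is smooth, and likewise its inverse. This proves Theorem~\ref{thm:main}(a).

\subsection*{Case: $W$ is of type $\Ct$}
We now prove part (b). Write $\R^{11}=\im\HH\oplus\HH\oplus\HH$, with coordinates $(z_0,z_1,z_2)$. Identify the first two summands with $\im\OO$ by the Cayley--Dickson construction, so that the maps $(z_0,z_1)\mapsto(qz_0\bar q,pz_1\bar q)$ with $p,q\in\Sp(1)$ lie in $\Aut(\OO)$. The stabilizer of $\mathbf i$ in $\Aut(\OO)$ is the group $\SU(3)$ of the complex structure given by $\mathbf j\mapsto\mathbf k$ and $z_1\mapsto z_1\mathbf i$.

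Extend this complex structure to $\mathbf i^\perp=\R^{10}$ by $z_2\mapsto z_2\mathbf i$. The resulting group $\SU(5)$ contains $\Sp(2)$, acting on $\HH\oplus\HH$ from the left. Let $D$ be the circle of maps
\[(z_0,z_1,z_2)\mapsto(qz_0\bar q,z_1\bar q,z_2\bar q),\qquad q\in\exp(\R\mathbf k).\]
It commutes with $\Sp(2)$. Its element $\kappa$ with $q=\mathbf k$ is antilinear on $\R^{10}$. Let $H$ be generated by $\kappa$ and the diagonal subgroup $\Sp(1)\times\Sp(1)$ of $\Sp(2)$, and put
\[G_0=DH,\qquad G_1=\SU(3)H,\qquad G_2=\Sp(2)H.\]
We prescribe the following local models at the vertices of the triangle with $m_{01}=m_{12}=4$ and $m_{02}=2$.

\begin{itemize}
\item The group $G_{01}=\Aut(\OO)DH\cong\Aut(\OO)\times\mathrm U(2)$ acts on $\im\OO\otimes(\R\mathbf i\oplus\R\mathbf j)$. Here the element $z_2\mapsto pz_2\bar q$ of $\mathrm U(2)$ acts on the second factor by conjugation with $q$. The orbits are those of $\SO(7)\times\SO(2)$. The vectors $\mathbf i\otimes\mathbf i+\mathbf j\otimes\mathbf j$ and $\mathbf i\otimes\mathbf i$ span a chamber, and their stabilizers are $G_0$ and $G_1$.
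\item The group $G_{12}=\SU(5)H$ acts by conjugation on the space of skew antilinear endomorphisms of $\R^{10}$, which is $\Lambda^2\C^5$. Let $\epsilon_s$ be right multiplication by $\mathbf k$ on the $s$-th copy of $\HH$, extended by zero. The vectors $\epsilon_2$ and $\epsilon_1+\epsilon_2$ span a chamber, and their stabilizers are $G_1$ and $G_2$.
\item The group $G_{02}=\Sp(2)D$ acts on $\R^5\oplus\R^2$ through $\SO(5)\times D/\la\kappa\ra$. The stabilizers along the walls of a chamber are $G_0$ and $G_2$.
\end{itemize}

In each case the stabilizer of the interior of the chamber is $H$. By the construction theorem of \cite{GZ}, polar representations at the vertices of a Coxeter chamber whose angles and isotropy groups match in this way are the local models of a closed polar manifold with that chamber. We obtain a hyperpolar $\SO(11)$-manifold of dimension $55-6+2=51$. The finite group $\pi_1(\SO(11)/H)$ maps onto its fundamental group. So its universal cover $M$ is a hyperpolar $\mathrm{Spin}(11)$-manifold of type $\Ct$, whose local models have the same orbits as those above.

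Suppose that $M$ were standard, with standard action $(P,X)$. On the level of Lie algebras, the slice representations of isotropy representations and of Hermann actions are isotropy representations of symmetric spaces. By Theorem~\ref{thm:dadok}, $\Lie P_{01}$ would act on $V_{01}$ as $\so(7)\oplus\so(2)$, and $\Lie P_{12}$ would act on $V_{12}$ as $\fu(5)$. The first statement implies that $\Lie P_1$ acts on $V_1=\R^6$ as $\so(6)$, and the second that it acts as $\fu(3)$. This contradiction proves Theorem~\ref{thm:main}(b).

\end{document}
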